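\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\ee}{\mathsf e}
\newcommand{\Lie}{\mathcal L}
\newcommand{\Rm}{\mathrm{Rm}}
\DeclareMathOperator{\Div}{div}

\title[The IPM flow blows up on every closed manifold]{The incompressible porous medium flow\\ blows up on every closed manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the incompressible porous medium (IPM) equation has smooth solutions with finite lifespan on every closed Riemannian manifold of dimension $n\ge2$, for every non-constant potential. The same holds for its double-bracket version on every closed K\"ahler manifold, and for compactly supported data on $\RR^n$. Moreover, smooth data that blow up in an arbitrarily short time are dense in $H^{n/2+1}$. Thus the condition $s>n/2+1$ in the local existence theorem of Khesin and Modin is sharp, endpoint included, near every density. The singularity can be placed at any point where the force is nonzero, and its rate is arbitrarily close to the smallest possible one. Finally, blow-up data accumulate in $C^\infty$ at every non-constant top-heavy equilibrium.
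\smallskip

\textbf{Keywords:} porous medium equation, double bracket flow, blow-up, critical Sobolev space
\smallskip

\textbf{MSC 2020:} 35B44, 35Q35, 58D25, 76S05
\end{abstract}

\maketitle

\section{Introduction}

This paper answers three questions about the lifespan of solutions to the incompressible porous medium (IPM) equation.

The first is whether the lifespan can be finite. Khesin and Modin \cite{KM} showed that the IPM equation with a potential $V$ is a gradient flow of double-bracket type. They also proved that on a closed K\"ahler manifold of dimension $2d$ it is locally well-posed in $H^s$ for $s>d+1$. For constant gravity in two flat dimensions, C\'ordoba and Mart\'inez-Zoroa \cite{CMZ} later obtained blow-up with a spatially smooth source, and Alp\"oge, Buckmaster and Coiculescu \cite{ABC} made the source smooth in time as well. Recently Zheng \cite{Z} and Dai \cite{D} removed the source: each constructs an odd smooth density on the flat torus $\mathbb T^2$ that blows up. Here we prove unforced blow-up on every closed manifold of dimension $n\ge2$ and for every non-constant potential, with no symmetry assumption. We also obtain it on $\RR^n$ from compactly supported data.

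The second question is whether the condition $s>d+1$ is needed. On the plane, Bianchini, C\'ordoba and Mart\'inez-Zoroa \cite{BCM} found small $H^2$ perturbations of the stable linear profile that leave $H^2$ instantly. We show that on each of the above manifolds \emph{every} smooth density is an $H^{n/2+1}$ limit of smooth densities whose lifespans tend to zero. The gradients of these solutions grow like $(T-t)^{-1}$, up to an arbitrarily small error in the exponent.

The last question is where blow-up data lie in stronger topologies, in which the lifespan is locally bounded below. We prove that they accumulate in $C^\infty$ at all non-constant equilibria with the heavier fluid on top. For instability of stratified states through long-time growth, see Kiselev and Yao \cite{KY}.

The proof builds on the works just cited. The cascade of nearly vertical layers is due to \cite{CMZ}. The one-sided bound on the pressure Hessian and the asymmetric wave profile come from the Euler construction \cite{OAI}. They were adapted to IPM in \cite{Z,D}, where one also finds the flat forms of the gain formula \eqref{eq:gain}, of Lemma~\ref{lem:K}(ii)--(iii), and of the expansion in Appendix~B. Stacking many scales in a critical norm is familiar from \cite{BL,EJ,BCM}. We add three ingredients. The first is a nonlinear stability estimate with polynomial constants, uniform under dilation of the manifold (Appendix~A). It lets us prescribe all waves explicitly at the singular time and solve the exact equation backward, without Gevrey classes. (Expansions of finite order are also used for the Euler equations in \cite{ABC2}, with approximate solutions at each step.) The second is the control of an indefinite term that appears in the K\"ahler case when $d\ge 2$. The third is a first layer made of many parallel waves, which gives the endpoint.

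\section{The IPM equation and its lifespan}

\subsection{Definition of the flow}

Let $M$ be a closed connected Riemannian manifold of dimension $n\ge2$, or let $M=\RR^n$. Let $G\not\equiv0$ be a smooth vector field on $M$. On $\RR^n$ we take $G$ constant, and a density is called smooth if it lies in every $H^m$. We treat two Lie algebras $\mathfrak g$ together, each with its $L^2$-orthogonal projection $P$:
\begin{itemize}
\item[(V)] $\mathfrak g$ consists of the divergence-free fields, and $PX=X-\nabla\Delta^{-1}\Div X$;
\item[(H)] $M$ is closed K\"ahler, $\mathfrak g$ consists of the Hamiltonian fields, and $PX=-J\nabla\Delta^{-1}\Div(JX)$.
\end{itemize}
The principal symbol $\Pi_k$ of $P$ is the orthogonal projection onto $k^\perp$ in case (V), and onto the line $\RR Jk$ in case (H). In both cases
\begin{equation}\label{eq:null}
\ip{\Pi_kX,k}=0 .
\end{equation}

\begin{definition}
The \emph{IPM equation} with force $G$ is
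\begin{equation}\label{eq:ipm}
\dot\rho+v\cdot\nabla\rho=0,\qquad v=B\rho:=P(\rho G).
\end{equation}
\end{definition}

For $G=-\nabla V$, case (V) is Darcy's law. Case (H) is the double-bracket flow $\dot\rho=-\{\Delta^{-1}\{V,\rho\},\rho\}$ of \cite{KM}, where the sign of $V$ is immaterial for us. Constant gravity on a flat torus is also allowed.

We use the standard local theory; see \cite[\S2.3]{KM} and \cite{CGO}. For $s>n/2+1$ one has the energy inequality
\begin{equation}\label{eq:energy}
\tfrac{d}{dt}\|\rho\|_{H^s}\le C\big(\|\rho\|_{C^1}+\|v\|_{C^1}\big)\|\rho\|_{H^s}\le C\|\rho\|_{H^s}^2 .
\end{equation}
A smooth datum has a unique smooth solution, which persists as long as its $H^s$ norm is bounded. Its lifespan is at least $c/\|\rho(0)\|_{H^s}$.

\subsection{Blow-up and the sharp Sobolev threshold}

\begin{theorem}\label{thm:main}
Consider \eqref{eq:ipm} in case (V) or (H). Let $\rho_*$ be any smooth function, let $G(x_*)\neq0$, and let $\varepsilon>0$. For every sufficiently small $T>0$ there is a smooth solution $\rho$ on $[0,T)$ such that
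\begin{itemize}
\item[(a)] $\|\rho(0)-\rho_*\|_{H^{n/2+1}}<\varepsilon$;
\item[(b)] $c\,(T-t)^{-1+\varepsilon}\le\|\nabla\rho(t)\|_{L^\infty}\le C\,(T-t)^{-1-\varepsilon}$ on $[0,T)$, for some $c,C>0$;
\item[(c)] as $t\to T$, $\rho(t)$ converges in every H\"older space $C^s$, $s<1$, to a function that is smooth away from $x_*$.
\end{itemize}
If $M=\RR^n$ and $\rho_*$ has compact support, then so has $\rho(0)$.
\end{theorem}

For constant $V$ every density is stationary. Together with \eqref{eq:energy}, Theorem~\ref{thm:main} therefore completes the local existence theorem of \cite{KM} as follows.

\begin{corollary}
Let $M$ be a closed K\"ahler manifold of dimension $2d$. All smooth solutions of the double-bracket IPM equation are global if and only if $V$ is constant. If $V$ is not constant and $\rho_*$ is any smooth density, then the lifespan of smooth solutions has a positive lower bound on some $H^s$-neighbourhood of $\rho_*$ if and only if $s>d+1$.
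\end{corollary}

\begin{theorem}\label{thm:eq}
Let $M$ be closed and $G=-\nabla V$, in case (V) or (H). Let $\rho_*=\Phi(V)$ be non-constant, where $\Phi$ is smooth and nondecreasing. Then the equilibrium $\rho_*$ is a $C^\infty$ limit of smooth data with finite lifespan.
\end{theorem}

\begin{remark}
No blow-up solution satisfies $\|\nabla\rho(t)\|_{L^\infty}\le C(T-t)^{-1+\varepsilon}$. Indeed, \eqref{eq:energy} and the logarithmic bound $\|v\|_{C^1}\le C+C\|\rho\|_{C^1}\log(2+\|\rho\|_{H^s})$ force $\int_0^T\|\nabla\rho\|_{L^\infty}dt=\infty$. So the upper exponent in (b) is optimal up to $\varepsilon$.
\end{remark}

\subsection{Reversed time and the Hessian of the energy}

Reversing time replaces $G$ by $-G$, and multiplying $G$ by a positive constant rescales time. \emph{From now on $G$ denotes the reversed force, normalized by $|G(x_*)|=1$.} Our task is to construct solutions that are singular at $t=0$ and smooth on $(0,T]$.

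For a smooth solution $\rho$ on $[0,T]$, let $\eta_t$ be the flow of $v$ and put $D_t=\partial_t+v\cdot\nabla$. The linearized operator is $Lz=D_tz+Bz\cdot\nabla\rho$. Define
\[
Q(\xi)=\ip{\nabla_\xi v,\xi}-\ip{\nabla\rho,\xi}\ip{G,\xi},
\]
and let $K(t)\ge0$ be the least number such that $Q(\xi)\le K(t)|\xi|^2$ on $TM$. In the gradient picture of \cite{KM}, $-\int_MQ$ is the Hessian of the energy, so $K$ measures the failure of convexity. A wave vector $k\neq0$ and its amplitude $w$ evolve along trajectories by
\begin{equation}\label{eq:ray}
\nabla_tk=-(\nabla v)^\top k,\qquad \dot w=-\gamma w,\qquad \gamma=\ip{\Pi_kG,\nabla\rho},\qquad w(0)=1 .
\end{equation}

\begin{lemma}\label{lem:K}
Let $\Lambda\ge2+T+\exp\int_0^TK\,dt+\sup|\nabla\rho|$ and $0\le s\le t\le T$. With $C$ depending only on $n$ and $\sup|G|$, we have
\begin{itemize}
\item[(i)] $|d(\eta_t\eta_s^{-1})|\le C\Lambda^3$ and $|d(\eta_s\eta_t^{-1})|\le C\Lambda^{3n}$;
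\item[(ii)] $w(t)\le C\Lambda^3w(s)$;
\item[(iii)] $\sup_t\|z\|_{L^2}\le C\Lambda^4\big(\|z(0)\|_{L^2}+\sup_t\|Lz\|_{L^2}\big)$ for every smooth $z$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) If $\nabla_t\xi=\nabla_\xi v$ along a trajectory, then $\ip{\nabla\rho,\xi}$ is constant and
\[
\tfrac12\tfrac d{dt}|\xi|^2=Q(\xi)+\ip{\nabla\rho,\xi}\ip{G,\xi}.
\]
Gr\"onwall's inequality gives the first bound. The second follows because the flow preserves volume.

(ii) Solve $\nabla_t\xi=\nabla_\xi v+w\Pi_kG$ with $\xi(s)=0$. The flow preserves the range of $\Pi_k$, which is the kernel of the transported covector $k$ or the line symplectically dual to it. Hence $\xi=\Pi_k\xi$. Also $\frac d{dt}\ip{\nabla\rho,\xi}=\gamma w$, so $w=w(s)-\ip{\nabla\rho,\xi}$. Therefore $\frac12\frac d{dt}|\xi|^2=Q(\xi)+w(s)\ip{G,\xi}$, and $|\xi|\le C\Lambda^2w(s)$.

(iii) Solve $D_tz_1=Lz$ with $z_1(0)=z(0)$, and $\partial_t\xi+[v,\xi]=Bz$ with $\xi(0)=0$. The flow preserves $\mathfrak g$, so $\xi(t)\in\mathfrak g$. Since $D_t\ip{\nabla\rho,\xi}=Bz\cdot\nabla\rho$, we have $z=z_1-\ip{\nabla\rho,\xi}$. Using $P\xi=\xi$ we get
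\[
\tfrac12\tfrac d{dt}\|\xi\|_{L^2}^2=\int_M\ip{\nabla_\xi v,\xi}+z\ip{G,\xi}=\int_MQ(\xi)+z_1\ip{G,\xi}.
\]
Thus $\|\xi\|_{L^2}\le C\Lambda^2\sup_t\|z_1\|_{L^2}$, while $\|z_1\|_{L^2}\le\|z(0)\|_{L^2}+T\sup_t\|Lz\|_{L^2}$.
\end{proof}

\section{Waves, layers, and their cascade}

\subsection{Dilations}

For $0<\ell\le1$, equation \eqref{eq:ipm} is invariant under the substitution
\[
(\mathsf g,G,\rho)\mapsto(\ell^{-2}\mathsf g,\ \ell G,\ \rho/\ell),
\]
where $\mathsf g$ is the metric. Working \emph{at scale $\ell$} means making this substitution. It does not change $|G|$, $|\nabla\rho|$, $|\nabla v|$ or $K$. We write $|\cdot|_m$ and $\|\cdot\|_m$ for the $C^m$ and $H^m$ norms at scale $\ell$, and we keep the symbols $H^s$ and $L^\infty$ for the original metric. Scaling and interpolation give, for a density $u$,
\begin{equation}\label{eq:scale}
\|u\|_{H^s}\le C\ell^{\,n/2+1-s}\|u\|_{n+2},\qquad 0\le s\le n+2 .
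\end{equation}

All constants $C$ below are independent of $\ell$. The dilated manifolds have uniformly bounded geometry, with $|G|_m\le C$ and curvature $|\Rm|_m\le C\ell^2$. Hence the interpolation inequalities, the embedding $|f|_m\le C\|f\|_{m+n}$, and the product estimate
\begin{equation}\label{eq:moser}
\|\nabla^if*\nabla^lg\|_0\le C\big(|f|_0\|g\|_{i+l}+|g|_0\|f\|_{i+l}\big)
\end{equation}
hold uniformly. Here $*$ denotes a contraction. The operators $B$ and $\nabla^2\Delta^{-1}$ are bounded in each norm $\|\cdot\|_m$, and for a contravariant $m$-tensor field $Y$,
\begin{equation}\label{eq:comm}
\big\|\nabla^m(Bf)(Y)-B\big(\nabla^mf(Y)\big)\big\|_0\le C|Y|_1\|f\|_{m-1}.
\end{equation}
For $\ell=1$ these are standard properties of classical pseudodifferential operators of order zero. In particular, \eqref{eq:comm} follows from Calder\'on's estimate $\|[B,g]f\|_{L^2}\le C\|g\|_{C^1}\|f\|_{H^{-1}}$; see \cite[\S3.6]{T}. They remain true for $\ell<1$, because dilation multiplies the lower-order terms by positive powers of $\ell$.

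For a function $\sigma$ and a solution $\rho$ on $[0,T]$ we put
\[
[\sigma]_m=\sup_t\big(|\nabla\sigma|_m+|\nabla B\sigma|_m+\ell|B\sigma|_0\big),\qquad
\Lambda_m(\rho)=2+T+e^{\int_0^TK\,dt}+[\rho]_m .
\]
Note that $\ell|B\sigma|_0=\|B\sigma\|_{L^\infty}$ and $[\sigma]_m\le C\sup_t\|\sigma\|_{m+n+1}$. The number $\Lambda_0(\rho)$ does not depend on $\ell$, and for a fixed smooth solution
\begin{equation}\label{eq:flat}
\Lambda_m(\rho)\to\Lambda_0(\rho)\quad\text{as }\ell\to0 .
\end{equation}

\subsection{Adding one wave}

Fix a smooth solution $\rho$ on $[0,T]$ and a scale $\ell$. A \emph{wave} is specified by a unit vector $\nu$ at $x_*$, an amplitude $a>0$, a radius $r\le r_0$, a number $\delta\in(0,1]$, and a frequency $\mu$. Here $r_0\le1$ is a small constant depending only on $M$.

Choose a $2\pi$-periodic function $f$ of mean zero with
\[
f'(0)=1,\qquad-\delta\le f'\le1,\qquad\|f\|_{C^m}\le C_m\delta^{-m}.
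\]
For $f'$ one can take a bump of width $\delta$, subtract its mean, and normalize. Fix also a cutoff $0\le\chi_0\le1$ that equals $1$ on $[0,\frac12]$ and $0$ on $[\frac34,\infty)$.

Let $\Omega_0$ be the closed ball of radius $r$ about $x_*$, and let $\Omega_t=\eta_t(\Omega_0)$. Let $\phi$ and $\chi$ be the functions on $\Omega_t$ transported by $v$ from
\[
\phi(0,x)=\ip{\nu,\exp_{x_*}^{-1}x},\qquad\chi(0,x)=\chi_0\big(|\exp_{x_*}^{-1}x|/r\big).
\]
Then $k=\nabla\phi$ solves \eqref{eq:ray}. Let $w$ be the corresponding amplitude, and put $\alpha=a\chi wf'(\mu\phi)$, extended by zero.

To leading order the wave adds $\alpha k$ to $\nabla\rho$ and $\alpha\,\Pi_kG\otimes k$ to $\nabla v$, where $(X\otimes k)\xi=\ip{k,\xi}X$. It therefore adds to $Q$ the form
\[
Q'(\xi)=-\alpha\ip{k,\xi}\ip{G-\Pi_kG,\xi}.
\]
Let $\kappa(t)\ge0$ be the least number with $Q'(\xi)\le\kappa(t)|\xi|^2$ on $TM$. Write $\hat k=k/|k|$ and $G-\Pi_kG=\ip{G,\hat k}\hat k+\zeta$. The vector $\zeta$ vanishes in case (V), but in case (H) it makes $Q'$ indefinite. For unit $\xi$ we have
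\begin{equation}\label{eq:kappa}
Q'(\xi)\le Caw|k|\ \text{ always},\qquad
Q'(\xi)\le Caw|k|\,(\delta+|\zeta|^2)\ \text{ where }\ip{G,\hat k}\ge\tfrac12 .
\end{equation}
For the second bound, complete the square in $\ip{\hat k,\xi}$ if $\alpha\ge0$, and use $|\alpha|\le a\delta w$ if $\alpha<0$.

\begin{proposition}\label{prop:wave}
Put $\Theta_m=\Lambda_m(\rho)+a+r^{-1}+\delta^{-1}$. For every $m\ge n+2$ there are $C$ and $m'\ge2$, depending only on $m$, $M$ and $G$, with the following property. If $\int_0^T\kappa\,dt\le1$ and $\mu\ge C\Theta_{m'}^C$, then the solution $\tilde\rho$ with datum
\[
\tilde\rho(0)=\rho(0)+a\mu^{-1}\chi f(\mu\phi)\big|_{t=0}
\]
is smooth on $[0,T]$. Moreover, with $u=\tilde\rho-\rho$, for all $t\in[0,T]$:
\begin{itemize}
\item[(a)] $|u|_0+|Bu|_0+|\nabla u-\alpha k|_0+|\nabla Bu-\alpha\,\Pi_kG\otimes k|_0\le a\mu^{-1/2}$;
\item[(b)] $\|u(t)\|_m\le a\mu^{-1}+a\mu^m\min\{1,\max_{\Omega_t}w\}$;
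\item[(c)] the trajectory of $x_*$ under $B\tilde\rho$ lies in $\Omega_t$, and along it $|\alpha-aw|\,|k|\le a\mu^{-1/2}$;
\item[(d)] $\tilde K\le K+\kappa+Ca\mu^{-1/2}$ and $\Lambda_1(\tilde\rho)\le\mu^{n+3}$.
\end{itemize}
\end{proposition}

The proof is in Appendix~B. Observe that $\tilde\rho$ does not depend on $m$. We take $m'$ nondecreasing in $m$, and we write $m_0$ for its value at $m=n+2$.

\subsection{Layers}

Fix a smooth orthonormal frame $\ee_1,\dots,\ee_n$ near $x_*$ with $\ee_1(x_*)=G(x_*)$. In case (H) we require $\ee_{2i}=J\ee_{2i-1}$. At scale $\ell$ the frame is multiplied by $\ell$. We compare tensors at different points through their components in this frame. In components, the first equation of \eqref{eq:ray} acquires a connection term of size $O(\|v\|_{L^\infty}|k|)$.

Fix $0<h\le\frac12$ and a constant $C_*$, and set $p=65/h$. To a large number $\lambda$ we attach
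\[
A=\lambda^p,\quad\tau=2\lambda^{2-p},\quad\beta=\lambda^{-1},\quad\nu=\cos\beta\,\ee_1+\sin\beta\,\ee_2,\quad S=\exp\big(\lambda^{1/(2+h)}\big).
\]
Primes on these five symbols refer to $\lambda'=\lambda^{1+h}$, so that $A'=\lambda^{65}A$. In the rest of this section, constants and the meaning of ``large'' may also depend on $x_*$, $h$ and $C_*$.

\begin{definition}
A smooth solution on $[0,T]$, with $\tau\le T\le\lambda^4$, is a \emph{$\lambda$-layer} if
\begin{itemize}
\item[(L1)] $\int_0^TK\,dt+\sup_t\|v\|_{L^\infty}\le C_*-2/\lambda$, and $|\nabla\rho|,|\nabla v|\le5A$ everywhere;
\item[(L2)] along the trajectory of $x_*$, for $0\le t\le\tau$,
\[
|\nabla\rho-A\nu|+|\nabla v-A\,\Pi_\nu\ee_1\otimes\nu|\le A\lambda^{-40}.
\]
\end{itemize}
\end{definition}

Both conditions are independent of the scale. By (L1), the trajectory in (L2) stays in the domain of the frame.

\begin{lemma}\label{lem:step}
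Let $\lambda$ be large, and let $\rho$ be a $\lambda$-layer with $\Lambda_{m_0}(\rho)\le S$. Add the wave with direction $\nu'$ and
\[
a=A',\qquad\delta=1/A',\qquad r=S^{-6},\qquad\mu=\exp(\lambda^{1/2}).
\]
Then Proposition~\ref{prop:wave} applies with $m=n+2$, and $\tilde\rho$ is a $\lambda'$-layer. Furthermore, $w\le e^{-\lambda/2}$ for $t\ge\tau$, and $|\nabla\tilde\rho(t)|_0\ge A/2$ for $t\le\tau$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:K}(i), $\Omega_t$ has diameter at most $CS^{-3}$. Since $[\rho]_1\le S$, for $t\le\tau$ the bound (L2) holds on all of $\Omega_t$ with right side $2A\lambda^{-40}$. There we also have $G=\ee_1+O(t+S^{-3})$, and $k(0)=\nu'+O(r)$.

\emph{Decay of the wave.} Put $\nu^\perp=-\sin\beta\,\ee_1+\cos\beta\,\ee_2$. In both cases (V) and (H) we have $\Pi_\nu\ee_1=-\sin\beta\,\nu^\perp$. So along each trajectory in $\Omega_t$,
\[
\dot k=A\sin\beta\,\ip{\nu^\perp,k}\nu+O(A\lambda^{-40}|k|),\qquad t\le\tau .
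\]
Without the error term, the solution starting at $\nu'$ is
\[
k_0=y(t)\nu-b\nu^\perp,\qquad b=\sin(\beta-\beta'),\qquad y(t)=\cos(\beta-\beta')-tAb\sin\beta .
\]
Let $t_1$ be the time at which $y=b$. As $b\sin\beta\ge\beta^2/2$, we have $t_1\le\tau$. On $[0,t_1]$ we have $b\le|k_0|\le1$, and the propagator of the unperturbed equation has norm at most $1+A\beta\tau\le3\lambda$. Since $A\tau=2\lambda^2$, Duhamel's formula gives $|k-k_0|\le C\lambda^{-37}$. Hence on $[0,t_1]$,
\[
|\hat k-\hat k_0|+\big||k|/|k_0|-1\big|\le C\lambda^{-36},\qquad
\int_0^{t_1}|\gamma-\gamma_0|\,dt\le C\lambda^{-34},
\]
where $\gamma_0=A\ip{\Pi_{k_0}\ee_1,\nu}$.

Define an acute angle $\vartheta$ by $\cot\vartheta=y/b$. It increases from $\beta-\beta'$ to $\pi/4$ on $[0,t_1]$, with $\dot\vartheta=A\sin\beta\sin^2\vartheta$. We have $\hat k_0=\cos(\beta-\vartheta)\ee_1+\sin(\beta-\vartheta)\ee_2$ and $|k_0|=b/\sin\vartheta$, and therefore
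\[
\gamma_0=A\sin(\vartheta-\beta)\sin\vartheta=(\cot\beta-\cot\vartheta)\dot\vartheta .
\]
Integration yields
\begin{equation}\label{eq:gain}
w|k|=\big(1+O(\lambda^{-34})\big)\exp\big(-(\vartheta(t)-\vartheta(0))\cot\beta\big),\qquad t\le t_1 .
\end{equation}
In particular $w(t_1)\le C\lambda e^{-3\lambda/4}$. By Lemma~\ref{lem:K}(i)--(ii) and $\log S=o(\lambda)$, it follows that $w+w|k|\le e^{-\lambda/2}$ on $[t_1,T]$.

\emph{Convexity.} On $[0,t_1]$ we have $\ip{G,\hat k}\ge\frac12$. The vector $\zeta$ vanishes for the pair $(k_0,\ee_1)$, so $|\zeta|\le C\lambda^{-36}$. Since $A'\tau=2\lambda^{67}$, \eqref{eq:kappa} gives
\[
\int_0^T\kappa\,dt\le CA'\tau\big(1/A'+\lambda^{-72}\big)+CA'Te^{-\lambda/2}\le C\lambda^{-5}.
\]
Moreover $\Theta_{m_0}\le CS^6$ and $\log S=o(\log\mu)$, so Proposition~\ref{prop:wave} applies.

\emph{The new layer.} By parts (a) and (d) of the proposition, the first quantity in (L1) increases by at most $1/\lambda$, and $\lambda'\ge2\lambda$. By \eqref{eq:gain} and the bound on $[t_1,T]$, the two gradients increase by at most $2A'+1$. This proves (L1).

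For $t\le\tau'$ we have $\dot k=O(A|k|)$, $\gamma=O(A)$ and $A\tau'\le2\lambda^{-62}$. Hence $k-\nu'$, $w-1$ and $G-\ee_1$ are $O(A\tau')$ on $\Omega_t$. By (a) and (c), the left side of (L2) for $\tilde\rho$ is at most
\[
C(A+A'A\tau')\le CA'\lambda'^{\,2}\lambda^{-65}\le A'\lambda'^{-40},
\]
because $\lambda'^{\,42}\le\lambda^{63}$. Finally, $\alpha=0$ on $\partial\Omega_t$, so $|\nabla\tilde\rho|\ge A/2$ there for $t\le\tau$.
\end{proof}

\subsection{The cascade}

Put $\lambda_{j+1}=\lambda_j^{1+h}$ and $\mu_{j+1}=\exp(\lambda_j^{1/2})$. Let $A_j,\tau_j,S_j$ be attached to $\lambda_j$.

\begin{proposition}\label{prop:cascade}
Let $m\ge n+2$ and $m''=m'+n+1$, and let $\lambda_0$ be large in terms of $m$. Suppose that $\rho_0$ is a $\lambda_0$-layer on $[0,T]$ with $\Lambda_{m''}(\rho_0)\le S_0$ at some scale $\ell$. Then there is a solution $\rho_\infty$, smooth on $(0,T]$, such that
\begin{itemize}
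\item[(a)] $\|\rho_\infty(T)-\rho_0(T)\|_m\le1/\lambda_0$;
\item[(b)] $\frac14t^{-1+h}\le|\nabla\rho_\infty(t)|_0\le Ct^{-1-2h}$ for $0<t\le\tau_0$;
\item[(c)] as $t\to0$, $\rho_\infty(t)$ converges in every $C^s$, $s<1$, to a function that is smooth away from $x_*$.
\end{itemize}
On $\RR^n$, if $\rho_0(0)$ has compact support, then so has $\rho_\infty(T)$.
\end{proposition}

\begin{proof}
We obtain $\rho_{j+1}$ from $\rho_j$ by Lemma~\ref{lem:step}, always at scale $\ell$. We must check that the bound on $\Lambda_{m'}$ propagates.

Suppose that $\rho_j$ has been constructed, with $j\ge1$, and let $l\ge 2$. The initial data are explicit, so $\|\rho_j(0)-\rho_0(0)\|_{l+n+1}\le C_l\mu_j^{C_l}$. Parts (b) and (d) of Proposition~\ref{prop:wave} give $\sup_t\|\rho_j-\rho_0\|_0+\Lambda_1(\rho_j)\le C\mu_j^C$. We now apply Proposition~\ref{prop:stab} to $\rho_j$, with $\sigma=\rho_0$ and $F=0$, and obtain
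\begin{equation}\label{eq:all}
\Lambda_l(\rho_j)\le C_l\big(\mu_j+[\rho_0]_{l+n+1}\big)^{C_l},
\end{equation}
with $C_l$ independent of $j$. Note that $S_0\le\mu_j$, and that $\log\mu_j=o(\log S_j)$ because $\frac{1+h}{2+h}>\frac12$. Taking $l=m'$, we get $\Lambda_{m'}(\rho_j)\le S_j$. So the construction continues for all $j$. For any other $l$, \eqref{eq:all} gives $\Lambda_l(\rho_j)\le S_j$ for all sufficiently large $j$.

Consequently, Proposition~\ref{prop:wave} applies to step $j$ with the given order $m$ for all $j\ge0$, and with any higher order for all large $j$. Whenever it applies, part (b) and Lemma~\ref{lem:step} give
\[
\|\rho_{j+1}(t)-\rho_j(t)\|_m\le A_{j+1}\big(\mu_{j+1}^{-1}+\mu_{j+1}^me^{-\lambda_j/2}\big)\le\lambda_j^{-2},\qquad\tau_j\le t\le T,
\]
provided $\lambda_j$ is large in terms of the order. Thus $\rho_j$ converges in every Sobolev norm, uniformly on compact subsets of $(0,T]$. The limit $\rho_\infty$ is a smooth solution and satisfies (a).

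If $\tau_{j+1}\le t\le\tau_j$, the same bound gives $|\nabla(\rho_\infty-\rho_{j+1})|_0\le1$. Hence
\[
A_j/4\le|\nabla\rho_\infty(t)|_0\le6A_{j+1}.
\]
For such $t$ we have $A_j\ge(2/t)^{1/(1+h)}$ and $A_{j+1}\le(2/t)^{(1+h)p/(p-2)}$. Since $(1+h)p/(p-2)\le1+2h$, this proves (b).

By Proposition~\ref{prop:wave}(a) and (L1), the $C^s$ norm of $\rho_{j+1}-\rho_j$ is at most $CA_{j+1}\mu_{j+1}^{-(1-s)/2}$ on all of $[0,T]$. This is summable for $s<1$. At $t=0$ the increments are supported in balls shrinking to $x_*$, which proves (c). The last claim follows because the velocities are uniformly bounded by (L1).
\end{proof}

\subsection{A first layer with small critical norm}

Let $\bar\rho$ be the smooth solution with $\bar\rho(0)=\rho_*$, on some short interval. Choose $C_*$ so that on this interval
\[
\int\bar K\,dt+\sup_t\|\bar v\|_{L^\infty}\le C_*-4,\qquad|\nabla\bar\rho|,\ |\nabla\bar v|\le C_* .
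\]
The next lemma splits one wave of amplitude $A$ into $N$ parallel waves at widely separated scales. Their gradients add up, while their critical norms add in squares.

\begin{lemma}\label{lem:seed}
For every large $\lambda$ there is a $\lambda$-layer $\rho_0$ on $[0,\tau]$ with $\|\rho_0(\tau)-\bar\rho(\tau)\|_{H^{n/2+1}}\le1/\lambda$, such that $\rho_0(0)-\rho_*$ has compact support.
\end{lemma}

\begin{proof}
Let $\bar x(t)$ be the trajectory of $x_*$ under $\bar v$. Let $(\bar k,\bar w)$ solve \eqref{eq:ray} along it, with $\bar k(0)=\nu$. Then $\bar k=\nu+O(\tau)$ and $\bar w=1+O(\tau)$ on $[0,\tau]$. For a solution $\rho$, let $\mathcal J\rho(t)$ be the pair $(\nabla\rho,\nabla v)$ evaluated along its own trajectory of $x_*$. Put
\[
\Gamma(t)=\bar w\,\big(\bar k,\ \Pi_{\bar k}G\otimes\bar k\big).
\]
By \eqref{eq:null}, \emph{the pair $(\bar k,\bar w)$ still solves \eqref{eq:ray} if any multiple of $\Gamma$ is added to the coefficients $\mathcal J\bar\rho$.}

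We construct solutions $\rho^0=\bar\rho,\rho^1,\dots,\rho^N$ on $[0,\tau]$. To pass from $\rho^{i}$ to $\rho^{i+1}$ we add, at a scale $\ell_{i+1}$, the wave with direction $\nu$, amplitude $a=A/N$, $\delta=1/A$, $r=r_0$, and frequency $\mu$. We choose first $\mu$, depending only on $\lambda$, then $N$, and then the scales one after another. Constants $C_\lambda$ are independent of $\mu$, $N$ and the scales.

Let $x^i(t)$ be the trajectory of $x_*$ for $\rho^i$. In the original metric, define
\[
E_i=\sup_t\Big(|\mathcal J\rho^i-\mathcal J\bar\rho-ia\Gamma|+\operatorname{dist}(x^i,\bar x)+\|v^i-\bar v\|_{L^\infty}\Big).
\]
We prove by induction that
\begin{equation}\label{eq:ind}
\begin{gathered}
E_i+\mu^{-1/2}\le\mu^{-1/2}(1+C_\lambda a)^i,\qquad\int_0^\tau K^i\,dt\le\int_0^\tau\bar K\,dt+\frac iN,\\
|\nabla\rho^i|,\ |\nabla v^i|\le C_*+3ia .
\end{gathered}
\end{equation}
The first bound implies $E_i\le e^{C_\lambda A}\mu^{-1/2}$. This is as small as we like in terms of $\lambda$, uniformly in $N$; in particular $E_i\le1$.

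Assume \eqref{eq:ind} for some $i<N$, and let $o(1)$ refer to $\ell_{i+1}\to0$. In the original metric, $\Omega_t$ shrinks to $x^i(t)$. So on $\Omega_t$ the coefficients of \eqref{eq:ray}, including the connection term, differ by $O(E_i)+o(1)$ from those given by $\mathcal J\bar\rho+ia\Gamma$ along $\bar x$. Gr\"onwall's inequality and the observation above give
\[
|k-\bar k|+|w-\bar w|\le C_\lambda E_i+o(1)\le\tau
\]
for large $\mu$ and small $\ell_{i+1}$. Hence $k-\nu$, $w-1$, $G-\ee_1$ and $\zeta$ are $O(\tau)$ on $\Omega_t$. Since $A\tau^2\le1$, \eqref{eq:kappa} yields
\[
\int_0^\tau\kappa\,dt\le Ca\tau(A^{-1}+\tau^2)\le C\tau/N .
\]
By \eqref{eq:flat} and \eqref{eq:ind}, $\Theta_{m_0}\le CA$ once $\ell_{i+1}$ is small. So Proposition~\ref{prop:wave} applies with $m=n+2$, for a frequency $\mu\ge A^2$ that depends only on $\lambda$. Parts (a) and (d) give the last two bounds in \eqref{eq:ind} for $i+1$. Parts (a) and (c) give
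\[
E_{i+1}\le E_i+C_\lambda a\,(E_i+\mu^{-1/2})+o(1).
\]
We take $\ell_{i+1}$ so small that the last term is below $a\mu^{-1/2}$, and absorb it into $C_\lambda$. This closes the induction.

Put $\rho_0=\rho^N$. Then (L1) follows from \eqref{eq:ind}. Condition (L2) holds because
\[
\mathcal J\rho_0=\mathcal J\bar\rho+A\Gamma+O(1)=A(\nu,\Pi_\nu\ee_1\otimes\nu)+O(\lambda^2).
\]

It remains to estimate the increments $u^i=\rho^i(\tau)-\rho^{i-1}(\tau)$. By Proposition~\ref{prop:wave}(b) and \eqref{eq:scale},
\[
\|u^i\|_{H^{n/2+1}}\le C\mu^{n+2}a,\qquad\|u^i\|_{H^0}\le C\mu^{n+2}a\,\ell_i^{\,n/2+1}.
\]
So $u^i\rightharpoonup0$ in $H^{n/2+1}$ as $\ell_i\to0$. When choosing $\ell_i$ we may therefore also require $|\ip{u^i,u^1+\dots+u^{i-1}}_{H^{n/2+1}}|\le a^2$. Then
\[
\|u^1+\dots+u^N\|_{H^{n/2+1}}^2\le C\mu^{2n+4}Na^2=C\mu^{2n+4}A^2/N,
\]
which is below $\lambda^{-2}$ for large $N$.
\end{proof}

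\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $h=\min\{\varepsilon/2,1/2\}$. Every small $T$ equals $\tau$ for some large $\lambda=\lambda_0$. Let $\rho_0$ be given by Lemma~\ref{lem:seed}, and let $m=n+2$. Since $\Lambda_0(\rho_0)\le CA_0$, \eqref{eq:flat} provides a scale $\ell$ at which $\Lambda_{m''}(\rho_0)\le S_0$. Proposition~\ref{prop:cascade} and \eqref{eq:scale} then give a solution $\rho_\infty$ with
\[
\|\rho_\infty(T)-\rho_*\|_{H^{n/2+1}}\le C/\lambda+\|\bar\rho(T)-\rho_*\|_{H^{n/2+1}}.
\]
The right side tends to zero with $T$. The function $\rho(t)=\rho_\infty(T-t)$ solves the equation with the original force and has all the stated properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eq}]
Choose $x_*$ with $d\rho_*(x_*)\neq0$. For the reversed force we have $\nabla\rho_*=gG$, with $g\ge0$ and $g(x_*)>0$. The solution $\rho_*$ is stationary, with $v=0$ and $Q=-g\ip{G,\xi}^2$. So $K=0$.

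Take $\ell=1$, $h=\frac12$, $C_*=4$ and $T=\lambda^4$. Add to $\rho_*$ the wave with direction $\nu$ and
\[
a=A,\qquad\delta=r=A^{-2},\qquad\mu=\exp(\lambda^{1/3}).
\]
Here $k=\nu+O(r)$ and $G=\ee_1+O(r)$ do not depend on time. We have $w=e^{-\gamma t}$, where $\gamma=g|\Pi_kG|^2$ satisfies $c\lambda^{-2}\le\gamma\le C$. By \eqref{eq:kappa}, $\int_0^T\kappa\,dt\le CT/A$. Also $\Theta_l\le C_lA^2$ for every $l$.

Fix $m\ge n+2$. For large $\lambda$, Proposition~\ref{prop:wave} yields a solution $\rho_0$ with
\[
\|\rho_0(T)-\rho_*\|_m\le A\mu^{-1}+A\mu^me^{-c\lambda^2}.
\]
It satisfies (L1) by parts (a) and (d). It satisfies (L2) by parts (a) and (c), since $w=1+O(\tau)$ for $t\le\tau$. Proposition~\ref{prop:stab} with $\sigma=\rho_*$ gives $\Lambda_{m''}(\rho_0)\le C\mu^C\le S$, because $\frac13<\frac1{2+h}$. Proposition~\ref{prop:cascade} now provides smooth data $\rho_\infty(T)$ with finite lifespan for the original force. They tend to $\rho_*$ in $H^m$ as $\lambda\to\infty$, and $m$ is arbitrary.
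\end{proof}

\section{Comments on the scope of the results}

The force enters the proof only through its smoothness and its nonvanishing at one point. This is why neither the geometry of $M$ nor the shape of $V$ matters in Theorem~\ref{thm:main}.

We do not prove that the singularities are stable under smooth perturbations. Our waves are added to the density, so we also do not claim that the blow-up data lie on a prescribed coadjoint orbit. Finally, the argument is specific to the Laplace inertia operator. For an inertia operator of higher order, the damping rate $\gamma$ decays with the frequency, and the separation of scales in Lemma~\ref{lem:step} is no longer available.

\section{Appendix A: Stability with polynomial constants}

Throughout the appendices we work at a fixed scale $\ell$. Let $\rho$ be a smooth solution on $[0,T]$. For every tensor field $U$,
\begin{equation}\label{eq:Lie}
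[\Lie_v,\nabla]U=\Sigma*U,\qquad\Sigma=\Lie_v\nabla=\nabla^2v+\Rm*v,\qquad|\Sigma|_{m-1}\le C[\rho]_m .
\end{equation}
Duhamel's formula, Lemma~\ref{lem:K}(i) and induction on $m$ then give
\begin{equation}\label{eq:transport}
\sup_t|U|_m\le C\Lambda_m(\rho)^C\Big(|U(0)|_m+\sup_t|(\partial_t+\Lie_v)U|_m\Big).
\end{equation}
This estimate is pointwise along trajectories, so it also holds on a domain transported by the flow.

\begin{proposition}\label{prop:stab}
Let $\sigma$ be any smooth function on $[0,T]\times M$, with residual $F=\partial_t\sigma+B\sigma\cdot\nabla\sigma$. Put $e=\rho-\sigma$. For $m\ge2$ and $\Lambda=\Lambda_1(\rho)+[\sigma]_m$,
\begin{equation}\label{eq:stab}
\sup_t\|e\|_m\le C\Lambda^C\Big(\|e(0)\|_m+\sup_t\|F\|_m+\sup_t\|e\|_0\Big),
\end{equation}
where $C$ depends only on $m$, $M$ and $G$. If $\sup_t|\nabla e|_0\le C^{-1}\Lambda_0(\rho)^{-4}$, the last term can be omitted. Moreover, for every smooth $z$,
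\begin{equation}\label{eq:lin}
\sup_t\|z\|_m\le C\Lambda_m(\rho)^C\Big(\|z(0)\|_m+\sup_t\|Lz\|_m\Big).
\end{equation}
\end{proposition}

\begin{proof}
The idea is that the top derivatives of $e$, evaluated on vector fields frozen into the flow, solve the linearized equation up to terms of lower order.

Take finitely many smooth vector fields that span every tangent space, multiply them by $\ell$, and push them forward by $\eta_t$. Let $Y$ run over their $m$-fold tensor products, and put $z_Y=\nabla^me(Y)$. Then $(\partial_t+\Lie_v)Y=0$. By \eqref{eq:transport} and Lemma~\ref{lem:K}(i),
\[
|Y|_1\le C\Lambda^C,\qquad|\nabla^me|\le C\Lambda^C\sum_Y|z_Y| .
\]
We have $D_te=-Be\cdot\nabla\sigma-F$. Repeated use of \eqref{eq:Lie} gives
\[
(\partial_t+\Lie_v)\nabla^me=\nabla^mD_te-\ip{\nabla^mv,\nabla e}+\sum_{i=2}^{m-1}\nabla^iv*\nabla^{m+1-i}e+\mathcal R .
\]
Here $\mathcal R$ is a sum of terms $\nabla^j\Rm*\nabla^iv*\nabla^le$ with $l\ge1$ and $i+l\le m-1$. Substitute $v=B\sigma+Be$. The two terms that contain $\nabla^mBe$ combine, since $\nabla\sigma+\nabla e=\nabla\rho$. We obtain
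\[
D_tz_Y=-\ip{\nabla^m(Be)(Y),\nabla\rho}-\nabla^mF(Y)+\mathcal R'(Y),
\]
where $\mathcal R'$ consists of $\mathcal R$ and of the terms
\begin{gather*}
\nabla^iBe*\nabla^{m+1-i}\sigma\quad(i\le m-1),\qquad
\nabla^iB\sigma*\nabla^{m+1-i}e\quad(2\le i\le m),\\
\nabla^iBe*\nabla^{m+1-i}e\quad(2\le i\le m-1).
\end{gather*}
The first two types have $L^2$ norm at most $C[\sigma]_m\|e\|_{m-1}$. For the third type we apply \eqref{eq:moser} to $\nabla^2Be$ and $\nabla^2e$, whose suprema are at most $[\rho]_1+[\sigma]_1$. For $\mathcal R$ we use $|\Rm|_m\le C\ell^2$ together with $\ell|B\sigma|_m+\ell|Be|_0\le C\Lambda$, and we apply \eqref{eq:moser} to $Be$ and $\nabla e$. Altogether $\|\mathcal R'\|_0\le C\Lambda\|e\|_{m-1}$.

By \eqref{eq:comm} we may replace $\nabla^m(Be)(Y)$ by $Bz_Y$, with an error of the same kind. Hence
\[
\|Lz_Y\|_0\le C\Lambda^C\big(\|F\|_m+\|e\|_{m-1}\big).
\]
Lemma~\ref{lem:K}(iii) now gives \eqref{eq:stab} with $\|e\|_{m-1}$ in place of $\|e\|_0$. The inequality $\|e\|_{m-1}\le C\|e\|_0^{1/m}\|e\|_m^{1-1/m}$ and Young's inequality complete the proof of \eqref{eq:stab}.

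Next, $Le=-F+Be\cdot\nabla e$ and $\|Be\cdot\nabla e\|_0\le C|\nabla e|_0\|e\|_0$. Under the smallness assumption, Lemma~\ref{lem:K}(iii) thus bounds $\sup_t\|e\|_0$ by $C\Lambda^4(\|e(0)\|_0+\sup_t\|F\|_0)$. For \eqref{eq:lin}, take $\sigma=\rho+\epsilon z$, divide by $\epsilon$, and let $\epsilon\to0$.
\end{proof}

\section{Appendix B: Geometric optics and the exact solution}

Here we prove Proposition~\ref{prop:wave}. Fix an integer $q\ge n+2$, the order of the expansion. Call a quantity \emph{tame} if it is at most $C\Theta_l^C$, with $C$ and $l$ depending only on $M$, $G$, $q$ and the number of derivatives involved. We denote tame quantities by $\Xi$. Only finitely many of them will occur for given $m$ and $q$. So the hypothesis on $\mu$ lets us assume that each is at most $\mu^{1/4}$.

\subsection{Profiles}

By Lemma~\ref{lem:K} and \eqref{eq:transport}, the $C^m$ norms of $\chi$, $k$, $|k|^{-1}$, $\gamma$ and $\log w$ on $\Omega_t$ are tame. So is $\sup w$, by Lemma~\ref{lem:K}(ii). We use two classes of functions and vector fields, with all bounds uniform in $t$.
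\begin{itemize}
\item $\mathcal M$ consists of those $\bar U(t,x)$ whose norms $\|\bar U\|_m$ are all tame.
\item $\mathcal W$ consists of the products $w\hat U(t,x,\theta)$, where $\hat U$ is $2\pi$-periodic with mean zero in $\theta$, is supported in $\operatorname{supp}\chi(t)$, and has tame $C^m$ norms.
\end{itemize}
The class $\mathcal W$ is preserved by $\nabla$, by $\partial_\theta^{\pm1}$, and by multiplication with functions of $(t,x)$ that have tame $C^m$ norms on $\Omega_t$. Since $w$ is tame, a product of two elements of $\mathcal W$ is the sum of its $\theta$-mean, which is in $\mathcal M$, and an element of $\mathcal W$. Hence $\mathcal M+\mathcal W$ is closed under products.

Both classes allow us to solve the linear problems with zero initial data. If $L\bar U\in\mathcal M$ and $\bar U(0)=0$, then $\bar U\in\mathcal M$ by \eqref{eq:lin}. If $(D_t+\gamma)U\in\mathcal W$ and $U(0)=0$, then $U\in\mathcal W$ by \eqref{eq:transport}, because $(D_t+\gamma)(w\hat U)=wD_t\hat U$.

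Write $U^\mu=U(t,x,\mu\phi(t,x))$. Then $D_t(U^\mu)=(D_tU)^\mu$ and $\nabla(U^\mu)=(\nabla U+\mu k\,\partial_\theta U)^\mu$. The volume of $\Omega_t$ is bounded, so
\begin{equation}\label{eq:Umu}
\|U^\mu(t)\|_m\le\Xi\,\mu^m\max_{\Omega_t}w,\qquad U\in\mathcal W .
\end{equation}

\begin{lemma}\label{lem:B}
There are linear maps $B_i\colon\mathcal W\to\mathcal W$, with $B_0U=U\,\Pi_kG$, such that
\[
\Big\|B(U^\mu)-\sum_{i<q}\mu^{-i}(B_iU)^\mu\Big\|_m\le\Xi\,\mu^{m-q}.
\]
\end{lemma}

\begin{proof}
The only nonlocal term in $B(U^\mu)$ is $\nabla\Delta^{-1}\Div(U^\mu\tilde G)$, where $\tilde G$ is $G$ or $JG$. Put $\pi_{-1}=\pi_0=0$, and define $\pi_1,\dots,\pi_{q+1}\in\mathcal W$ recursively by
\[
|k|^2\partial_\theta^2\pi_i+(2k\cdot\nabla+\Delta\phi)\partial_\theta\pi_{i-1}+\Delta\pi_{i-2}=
\begin{cases}\ip{k,\tilde G}\partial_\theta U,&i=1,\\ \Div(U\tilde G),&i=2,\\0,&i\ge3.\end{cases}
\]
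Then $\pi=\sum\mu^{-i}\pi_i^\mu$ satisfies $\Delta\pi=\Div(U^\mu\tilde G)+\mu^{-q}E$ with $\|E\|_m\le\Xi\mu^m$. The function $E$ has integral zero and is supported in $\Omega_t$. The Poincar\'e inequality on the ball $\Omega_0$, applied to $\psi\circ\eta_t$, gives $|\int E\psi|\le\Xi\|E\|_0\|\nabla\psi\|_0$ for all test functions $\psi$. Thus $\|\nabla\Delta^{-1}E\|_0\le\Xi\|E\|_0$. Higher derivatives are controlled by the boundedness of $\nabla^2\Delta^{-1}$. Expanding $\nabla\pi$ in powers of $\mu^{-1}$ proves the lemma. Its leading term is $\ip{\hat k,\tilde G}\hat k\,U^\mu$, which gives the formula for $B_0$.
\end{proof}

\subsection{The approximate solution}

We seek $\sigma=\rho+u_q$ with
\[
u_q=\sum_{j=1}^q\mu^{-j}(\bar U_j+U_j^\mu),\qquad\bar U_1=0,\qquad U_1=a\chi wf(\theta),
\]
where $\bar U_j\in a\mathcal M$ and $U_j\in a\mathcal W$ vanish at $t=0$ for $j\ge2$. In particular $\sigma(0)=\tilde\rho(0)$. Put $X_j=B\bar U_j+\sum_{i=1}^jB_{j-i}U_i$. By Lemma~\ref{lem:B},
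\begin{equation}\label{eq:Buq}
\Big\|Bu_q-\sum_{j=1}^q\mu^{-j}X_j^\mu\Big\|_m\le a\,\Xi\,\mu^{m-q-1}.
\end{equation}
The residual of $\sigma$ is $F=Lu_q+Bu_q\cdot\nabla u_q$. Its coefficient of $\mu^{-j}$, for $j\le q$, is
\[
D_t(\bar U_j+U_j)+\ip{X_j,\nabla\rho}+\sum_{i+l=j}\ip{X_i,\nabla(\bar U_l+U_l)}+\sum_{i+l=j+1}\ip{X_i,k}\partial_\theta U_l .
\]
By \eqref{eq:null}, $\ip{X_1,k}=0$, and $\ip{X_j,k}$ does not involve $U_j$. For $j=1$ the coefficient is therefore $(D_t+\gamma)U_1=0$. For $j\ge2$ it has the form
\[
L\bar U_j+(D_t+\gamma)U_j+\ip{B\bar U_j,k}\partial_\theta U_1-\bar H_j-H_j,
\]
where $\bar H_j\in a\mathcal M$ and $H_j\in a\mathcal W$ are determined by the earlier profiles. (Here we use that $a$ is tame.) We first solve $L\bar U_j=\bar H_j$. Then we solve $(D_t+\gamma)U_j=H_j-\ip{B\bar U_j,k}\partial_\theta U_1$, whose right side lies in $a\mathcal W$.

All coefficients up to order $q$ now vanish. The remaining products and the error in \eqref{eq:Buq} give
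\begin{equation}\label{eq:res}
\|F\|_m\le a\,\Xi\,\mu^{m-q}.
\end{equation}
From \eqref{eq:Umu}, \eqref{eq:Buq} and $q\ge n+2$ we also read off
\begin{equation}\label{eq:approx}
\begin{gathered}
|u_q|_0+|Bu_q|_0+|\nabla u_q-\alpha k|_0+|\nabla Bu_q-\alpha\,\Pi_kG\otimes k|_0\le a\,\Xi\,\mu^{-1},\\
|\ip{Bu_q,k}|\le a\,\Xi\,\mu^{-2}\ \text{ on }\Omega_t,\qquad
\|u_q(t)\|_m\le a\,\Xi\big(\mu^{-2}+\mu^{m-1}\max_{\Omega_t}w\big).
\end{gathered}
\end{equation}
In particular $[\sigma]_m\le\mu^{m+n+1}$, with an exponent that does not depend on $q$.

\subsection{The exact solution}

Put $e=\tilde\rho-\sigma$, so that $e(0)=0$, and let $q_0=4(n+3)+1$. Suppose that $\tilde\rho$ is smooth on $[0,t_*]$ and that $\|e\|_{n+2}\le\mu^{-q_0}$ there. By \eqref{eq:approx},
\[
\tilde K\le K+\kappa+Ca\,\Xi\,\mu^{-1}+C\mu^{-q_0}.
\]
Hence $\int_0^{t_*}\tilde K\,dt\le\int_0^TK\,dt+2$, and $\Lambda_1(\tilde\rho)\le\mu^{n+3}$ on this interval. By the choice of $q_0$, the smallness assumption of Proposition~\ref{prop:stab} holds for the exact solution $\tilde\rho$. That proposition and \eqref{eq:res} give
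\[
\|e\|_m\le\mu^{C_m}\,a\,\mu^{m-q}\quad\text{on }[0,t_*],
\]
with $C_m$ independent of $q$. We now fix $q\ge C_m+m+q_0+2$. Then $\|e\|_m\le a\mu^{-q_0-2}\le\mu^{-q_0-1}$, which improves the assumed bound. By continuity and the continuation criterion, $\tilde\rho$ is smooth on $[0,T]$, and these estimates hold there.

Since $u=u_q+e$, the bounds \eqref{eq:approx} hold for $u$ as well, with a larger $\Xi$. Parts (a), (b) and (d) follow; for (b) we use that $\max w$ is tame.

Finally, let $\tilde x(t)$ be the trajectory of $x_*$ under $B\tilde\rho$. The point $\eta_t^{-1}(\tilde x(t))$ moves with speed at most $|d\eta_t^{-1}|\,|Bu|_0\le\Xi\mu^{-1}$. So it stays within $r/2$ of $x_*$, and $\chi=1$ along $\tilde x$. Moreover,
\[
\tfrac d{dt}\phi(t,\tilde x(t))=\ip{Bu,k}=O(\Xi\mu^{-2}).
\]
Therefore $f'(\mu\phi)=1+O(\Xi\mu^{-1})$ along $\tilde x$, which proves (c). \qed

\end{document}
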